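# Quantum algorithms for group convolution and deconvolution over arbitrary finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castelazo et al. showed how to apply group convolutions to quantum states in the Fourier regime, provided that the group has an efficient quantum Fourier transform. Such transforms are known only for particular families of groups. We remove this assumption. For any finite group given by circuits for its group law on $n$-bit strings, we construct the transform, and with it block encodings of convolution and cross-correlation, using $\mathrm{poly}(n,k,\log\frac1\epsilon)$ gates. Here $k$ is the index of the solvable radical. The cost is polynomial in $n$ for every solvable group, and for every finite group it is polynomial in $n$ and the largest irreducible dimension $d_{\max}$. Consequently, general well-conditioned filters given in the Fourier regime can be applied in polynomial time exactly when $d_{\max}$ is polynomial. Over solvable groups, filters with sparse Fourier blocks need no restriction on $d_{\max}$. Removing the dependence on $k$ would place graph isomorphism in BQP.

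## I. Introduction

Linear maps that respect a symmetry appear throughout signal processing, numerical analysis and machine learning. On functions over a finite group $G$, the basic examples are convolution and cross-correlation with a filter $m$:

$$
(m\circledast x)(u)=\sum_{v\in G}m(uv^{-1})x(v),\qquad (m\star x)(u)=\sum_{v\in G}m(vu^{-1})x(v). \tag{1}
$$

Castelazo et al. [1] gave two ways to apply the corresponding matrix $M$ to a quantum state. The first writes $M$ as a sum of unitaries and pays the normalization $\|m\|_1$, which can exceed $\|M\|$ exponentially. The second works in the Fourier regime and takes time $O(T_B\kappa d_{\max}/\|M\|)$, where $\kappa$ is the condition number. The factor $T_B$ includes a quantum Fourier transform (QFT) over $G$, so this method is efficient only on groups for which a QFT has been found. The known families, surveyed in [2], do not cover general $p$-groups. For unitriangular matrix groups, wild representation theory has been regarded as an obstacle to any general QFT [3].

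In this work we build the transform from the group law alone. Let group elements be $n$-bit strings, and let $k$ be the index of the largest solvable normal subgroup of $G$. We prove the following.

1. The QFT over $G$ has circuits of size $\mathrm{poly}(n,k,\log\frac1\epsilon)$ (Theorem 8). In particular, every solvable group with an efficient group law has an efficient QFT.
2. The runtime bound of [1] holds for **every finite group**, with $T_B$ polynomial in $n$, $d_{\max}$ and the number of bits of precision. For **every solvable group**, $T_B$ does not depend on $d_{\max}$ (Lemma 9 and Theorem 10).
3. For general filters a polynomial dependence on $d_{\max}$ is necessary. For filters with scalar Fourier blocks, the dependence on $k$ cannot be dropped unless graph isomorphism is in BQP (Proposition 11).

After reviewing related work (Section II) and our tools (Section III), we give an algorithm for canonical orbit representatives (Section IV) and use it to construct the QFT (Section V). We then treat convolution (Section VI), deconvolution (Section VII) and an example (Section VIII), and close with open questions (Section IX).

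## II. Related works

*Quantum Fourier transforms.* Efficient circuits are known for abelian groups, certain metacyclic groups [4], symmetric groups [5], certain metabelian groups and wreath products [6], and $\mathrm{GL}_2(\mathbb F_q)$ [2]. Püschel, Rötteler and Beth [7] describe a recursion for solvable groups and obtain efficient circuits for 2-groups with a cyclic subgroup of index two. The general frameworks take representation-theoretic procedures as input. That of [6] needs an algorithm for navigating the Bratteli diagram. The little group algorithm of [2], which is close to our Lemma 5, needs orbit procedures and assumes that representations extend to their inertia groups.

*Classical Fourier transforms.* Our split into a commuting case and a nondegenerate case comes from Clifford theory [8]. Cheng [9] recently used this same split, with Weil representation operators in the second case, to obtain non-uniform classical circuits of size $O(|G|\log|G|)$ for solvable groups. Such circuits can contain a table of every orbit and cocycle. A circuit of polylogarithmic size must compute these data in superposition, leave no garbage, and avoid a multiplicative overhead at each level. Doing so is our main technical contribution.

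*Algorithms for solvable groups.* We rely on the quantum algorithms of [10, 11]. Section IV adapts the divide-and-conquer method of Luks [12], who computed vector stabilizers in solvable matrix groups when the relevant primes are small. It also uses the canonization ideas of Babai and Luks [13] and Suprunenko's analysis of primitive solvable linear groups [14]. We need canonical representatives and arbitrary primes, so we give a full proof.

*Quantum linear algebra.* We use sparse block encodings [15], optimal linear system solvers [16, 17] and the idea of fast inversion [18]. The improvements in sparsity and condition number that these provide are due to those works.

## III. Preliminaries

### A. Group algebras and Fourier transforms

We identify $\sum_g x_g|g\rangle$ with $x=\sum_g x_g g$ in the group algebra $\mathbb C[G]$, where $g^*=g^{-1}$. Convolution is $x\mapsto mx$ and right convolution is $x\mapsto xm$. The two cross-correlations are their transposes. We call these four maps the *group operations*.

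Given a complete set of irreducible unitary representations (irreps) $\rho$ of dimensions $d_\rho$, put $\hat x(\rho)=\sum_g x_g\rho(g)$. The QFT is the isometry

$$
F_G|x\rangle=\sum_{\rho}\sqrt{\frac{d_\rho}{|G|}}\sum_{a,b=1}^{d_\rho}\hat x(\rho)_{ab}\,|\rho,a,b\rangle . \tag{2}
$$

It turns convolution into $\bigoplus_\rho\hat m(\rho)\otimes I$ and right convolution into $\bigoplus_\rho I\otimes\hat m(\rho)^T$.

For a one-dimensional character $\lambda$ of a subgroup $K$, let $e_\lambda=|K|^{-1}\sum_{y\in K}\overline{\lambda(y)}\,y$. This is a self-adjoint idempotent, and $ye_\lambda=\lambda(y)e_\lambda$ for $y\in K$.

We use two published bounds.

- **(F1)** Every finite group has a nilpotent normal subgroup of index at most $d_{\max}^4$ [19]. Hence $k\le d_{\max}^4$.
- **(F2)** A primitive solvable permutation group of degree $c$ has order at most $c^{13/4}$. An irreducible solvable linear group on a finite vector space $V$ has order at most $|V|^{9/4}$ [20].

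### B. Computing in black-box groups

The group $G$ is given by $\mathrm{poly}(n)$ generators, and each element has a unique $n$-bit encoding. Reversible multiplication and inversion count as one gate each. Permutation groups and matrix groups over finite fields fit this model.

We call a *single-valued* function **tractable** if a bounded-error quantum algorithm evaluates it in time $\mathrm{poly}(n,k)$. By repetition and uncomputation, $|z\rangle|0\rangle\mapsto|z\rangle|f(z)\rangle$ can then be implemented to operator norm error $\delta$ with overhead $O(\log\frac1\delta)$ [21]. A bijection that is tractable in both directions can be applied in place.

Factoring and discrete logarithms in finite fields are tractable [22]. So are the following two functions in a solvable black-box group [10, 11]:

- the order of a subgroup given by generators;
- the least $a\ge0$ with $g\in b^aN$, when $b$ normalizes the subgroup $N$ and $g\in\langle b\rangle N$.

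We also need two randomized routines whose outputs are not unique. One is Rónyai's Las Vegas algorithm [23], which finds a proper nonzero common invariant subspace of matrices over $\mathbb F_p$, or reports that none exists, in time polynomial in the input length. The other finds a generator of the multiplicative group of a finite field by sampling elements and computing their orders.

All our calls to these routines have inputs of at most $\ell=\mathrm{poly}(n,k)$ bits. We reduce their failure probability to $2^{-\ell-n}$ and let every call read the same random string, chosen once in advance. By a union bound, this string works for all inputs with probability $1-O(2^{-n})$. Both routines are then tractable functions. The same preprocessing finds the solvable radical of $G$ (Appendix A.2).

**Lemma 1 (Subgroup computations).** *Let $\Gamma$ be a black-box group with encoding length $\mathrm{poly}(n)$, and let $R$ be a solvable normal subgroup of index at most $k$. Fix generators of both. For subgroups given by generators, the following are tractable.*

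*(a) For $H\le\Gamma$: its order, membership in it, $H\cap R$, and a generating set that depends only on $H$.*

*(b) For $H\le\Gamma$: a numbered left transversal $\tau_1,\dots,\tau_{|\Gamma:H|}$, in the sense that $(a,h)\mapsto\tau_ah$ and its inverse are tractable.*

*(c) For $H\le R$ and a homomorphism to a black-box group given on generators: values, kernel and preimages.*

*(d) For normal subgroups $K<D\le R$ of $\Gamma$: a minimal normal subgroup $E/K$ of $\Gamma/K$ inside $D/K$, with a basis and coordinates for this elementary abelian group.*

Let $X_i,Z_i$ be the shift and clock operators on $r$ qudits of prime dimension $p$, with $p^r\le2^n$, and let $\omega=e^{2\pi i/p}$. We need Clifford operators together with their global phases.

**Lemma 2 (Clifford operators as a black-box group).** *One can assign to each $S\in\mathrm{Sp}_{2r}(\mathbb F_p)$ an efficiently computable Clifford circuit $W_S$ with symplectic action $S$, with $W_I=I$, so that*

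$$
\mathcal C=\{\zeta X^uZ^wW_S:\ \zeta^{8p}=1,\ u,w\in\mathbb F_p^r,\ S\in\mathrm{Sp}_{2r}(\mathbb F_p)\}
$$

*is a group. The encoding $(\zeta,u,w,S)$ is unique, and multiplication and inversion are tractable.*

Both lemmas collect standard techniques, and we defer their proofs to Appendix A.

### C. Block encodings

A unitary $U$ block encodes $A$ if $(\langle0|\otimes I)U(|0\rangle\otimes I)=A$. Suppose that $B$ has entries of modulus at most one, and at most $s$ nonzero entries in each row and column. Then $B/s$ can be block encoded to error $\delta$ with $O(1)$ calls to oracles for the values and positions of these entries. The number of additional gates is polynomial in the number of qubits and $\log\frac s\delta$ [15, Lemma 48].

## IV. Canonical orbit representatives

Our circuit labels irreps by orbits of characters. Different members of an orbit must produce exactly the same label, since otherwise they would not interfere. The orbits can be exponentially large, so we divide and conquer using the following lemma.

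**Lemma 3 (Splitting an irreducible group).** *Let $L$ be a solvable irreducible linear group on $V=\mathbb F_p^r$, with $p^r\le2^n$. It is tractable to find a normal subgroup $N$ for which one of the following holds.*

*(i) We have an explicit decomposition of $V$ into $c\ge2$ $N$-invariant subspaces of equal dimension, and $|L:N|\le c^4$.*

*(ii) The linear span of $N$ is a field, and $|L:N|\le r^8$.*

*Proof.* We maintain an abelian normal subgroup $A$, initially trivial.

*Step 1.* Let $\mathbb K$ be the span of $A$. Find an irreducible $A$-submodule of $V$ and its annihilator $J\subseteq\mathbb K$. If $J\ne0$, the subspace killed by $J$ is a proper homogeneous component of $V$. By Clifford's theorem, $V$ is the direct sum of the $L$-translates of this component. Merge the translates along block systems until $L$ permutes the resulting $c\ge2$ summands primitively. The kernel of this action satisfies (i) by (F2).

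*Step 2.* If $J=0$, then $\mathbb K$ is a field by Schur's lemma, and $A$ is cyclic. Set $P=A$. We maintain that $P$ is normal in $L$, that $Z(P)=A$, and that $P/A$ is a direct product of minimal normal subgroups of $L/A$.

Compute $C_L(P)$ as the kernel of conjugation on the span of $P$. Stop if it equals $A$. Otherwise find a minimal normal subgroup $E/A$ of $L/A$ inside $C_L(P)/A$. If $E$ is abelian, return to Step 1 with $A=E$. If not, minimality gives $Z(E)=A$. As $E$ commutes with $P$, we have $E\cap P=A$ and $Z(PE)=A$. Replace $P$ by $PE$ and repeat. Each pass enlarges $A$, or enlarges $P$ with $A$ fixed, so there are $O(\log^2|L|)$ passes.

Suppose that we stop with $C_L(P)=A$. We show that $N=A$ satisfies (ii).

Coset representatives of $A$ in $P$ are joint eigenvectors for conjugation by $P$ on $\mathrm{End}_{\mathbb K}(V)$. Their systems of eigenvalues are distinct because $Z(P)=A$. They are therefore linearly independent, and $|P:A|\le r^2$.

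The group $L/C_L(A)$ embeds in $\mathrm{Aut}(\mathbb K)$, so it has order at most $r$. Applying (F2) to each irreducible factor of $P/A$ gives $|L:C_L(P/A)|\le r^{9/2}$. Finally, let $Q=C_L(A)\cap C_L(P/A)$. The map $g\mapsto[g,\cdot\,]$ is a homomorphism $Q\to\mathrm{Hom}(P/A,A)$ with kernel $C_L(P)=A$. Since $A$ is cyclic, $|Q:A|\le|P:A|\le r^2$. Altogether $|L:A|\le r^{1+9/2+2}\le r^8$. ∎

**Proposition 4 (Canonizing a point).** *Let $\Gamma,R$ be as in Lemma 1, and let $\Gamma$ act on $V=\mathbb F_p^r$, $p^r\le2^n$, by tractable affine maps. There is a tractable function that sends $v$ to a point $v^\circ$, an element $t\in\Gamma$ with $tv=v^\circ$, and generators of the stabilizer $\Gamma_{v^\circ}$. The point $v^\circ$ and these generators depend only on the orbit of $v$.*

*Proof.* Every subgroup is stored through the generators of Lemma 1(a). Choices made from a subgroup and its action are thus independent of how the subgroup was reached. We use two rules for canonizing under a subgroup $H$.

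*Coset rule.* Let $H=\bigcup_iNg_i$. Canonize each $g_iv$ under $N$, with transporting element $t_i$, and let $v^\circ$ be the lexicographically least result. The results are the canonical points of all $N$-orbits in $Hv$, so $v^\circ$ depends only on $Hv$. The elements that send $v$ to $v^\circ$ form the union of the cosets $N_{v^\circ}t_ig_i$ over the minimizing indices $i$. Hence $H_{v^\circ}$ is generated by $N_{v^\circ}$ and the elements $t_ig_i(t_jg_j)^{-1}$ for minimizing $i,j$.

*Fiber rule.* Let $U\le V$ be invariant under the linear parts of $H$. Canonize $v+U$ in $V/U$, obtaining a coset $Y$, a transporting element $t$, and the stabilizer $H_Y$. Then canonize $tv$ under $H_Y$ in the affine space $Y$, in coordinates determined by $Y$. This is correct because $Hv\cap Y$ is a single $H_Y$-orbit, and any element that fixes a point of $Y$ lies in $H_Y$.

One use of the coset rule reduces $\Gamma$ to $R$. Now let $H\le R$, let $\bar H$ be its image in the affine group, and let $L$ be its group of linear parts.

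*Case 1: $L$ is reducible.* Find an invariant subspace and apply the fiber rule.

*Case 2: $L$ is irreducible and $\bar H$ contains a nonzero translation.* The translations in $\bar H$ form an $L$-invariant subspace, so all translations occur. Return $v^\circ=0$ and a preimage of the translation by $-v$. Multiply each generator of $H$ by a preimage of a translation so that the product fixes $0$. These products have linear parts that generate $L$. Together with the kernel of the action, they therefore generate $H_0$.

*Case 3: $L$ is irreducible and $\bar H$ contains no nonzero translation.* Then $\bar H\cong L$, and we claim that $\bar H$ fixes a point. If $\bar H\neq1$, take a minimal normal subgroup $B$, which has prime power order. By irreducibility, its linear parts fix no nonzero vector. So $B$ is not a $p$-group, and averaging a $B$-orbit gives a fixed point of $B$. This point is unique, and hence fixed by $\bar H$.

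Find a fixed point by linear algebra and make it the origin. Apply Lemma 3, and then apply the coset rule to the preimage of $N$ in $H$. In outcome (i), the fiber rule canonizes under this preimage with $c$ calls in dimension $r/c$.

In outcome (ii), choose a generator $\gamma$ of $\mathbb K^\times$ and a $\mathbb K$-basis of $V$. We have $N=\langle\gamma^j\rangle$ with $j=|\mathbb K^\times|/|N|$. Each nonzero $N$-orbit contains exactly one vector whose first nonzero coordinate is $\gamma^i$ with $0\le i<j$. A discrete logarithm finds this vector and the transporting scalar. Its stabilizer in $N$ is trivial, while $0$ is fixed by all of $N$. Lemma 1(c) lifts these answers to $H$.

It remains to count calls. A call in dimension $r$ that recurses makes either two calls whose dimensions sum to $r$, or between $2$ and $c^5$ calls in dimension $r/c$. By induction the recursion tree has at most $r^5$ leaves, and hence fewer than $2r^5$ vertices. The work at each vertex is tractable. ∎

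## V. Quantum implementation of the Fourier transform

A **node** is a tuple $\nu=(\Gamma,R,K,\lambda)$. Here $K\le R$ are normal subgroups of $\Gamma$, the group $R$ is solvable of index at most $k$, and $\lambda$ is a $\Gamma$-invariant one-dimensional character of $K$. We store generators of the groups, and the values of $\lambda$ on generators as rational angles. The idempotent $e_\lambda$ is central, and we put

$$
\mathcal A_\nu=e_\lambda\mathbb C[\Gamma].
$$

The root node has $\Gamma=G$, $R$ the solvable radical and $K=1$, so its algebra is $\mathbb C[G]$.

For a numbered transversal of $K$, the vectors $\sqrt{|K|}\,\tau_ie_\lambda$ form an orthonormal basis of $\mathcal A_\nu$. The map

$$
|i\rangle\longmapsto\sqrt{|K|}\,|\tau_ie_\lambda\rangle \tag{3}
$$

is efficient. Indeed, Lemma 1(b) numbers the elements of $K$, so we can prepare their uniform superposition. We then apply the phases $\overline{\lambda(y)}$ and perform $(i,y)\mapsto\tau_iy$ in place.

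A **reduction** of $\nu$ is a $*$-isomorphism $\bigoplus_\eta\Phi_\eta:\mathcal A_\nu\to\bigoplus_\eta\mathrm{Mat}_{D_\eta}(\mathcal A_{\nu_\eta})$ together with an isometry

$$
|x\rangle\longmapsto\sum_\eta c_\eta\sum_{a,b=1}^{D_\eta}|\eta,a,b\rangle\,|\Phi_\eta(x)_{ab}\rangle,\qquad c_\eta>0. \tag{4}
$$

It is *efficient* if $\nu_\eta$ and $D_\eta$ are tractable from $(\nu,\eta)$, and (4) can be implemented to error $\delta$, controlled on $\nu$, with $\mathrm{poly}(n,k,\log\frac1\delta)$ gates.

If $K<R$, use Lemma 1(d) to choose a minimal normal subgroup $E/K$ of $\Gamma/K$ inside $R/K$. It is a vector space over some $\mathbb F_p$. Since $K/\ker\lambda$ is central in $\Gamma/\ker\lambda$, the pairing $(yK,zK)\mapsto\lambda([y,z])$ is a $\Gamma$-invariant alternating form on this space. By minimality, the form is either trivial or nondegenerate.

### A. Reduction in the commuting case

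**Lemma 5.** *If the form is trivial, then $\nu$ has an efficient reduction to the nodes $\nu_\eta=(\Gamma_\eta,R\cap\Gamma_\eta,E,\eta)$. Here $\eta$ runs over orbit representatives of the extensions of $\lambda$ to $E$, and $\Gamma_\eta$ is the stabilizer of $\eta$.*

*Proof.* Let $y_1,\dots,y_r$ lift a basis of $E/K$, and fix $p$-th roots $\zeta_i$ of $\lambda(y_i^p)$. As $E/\ker\lambda$ is abelian, $\lambda$ has $p^r$ extensions $\mu$. They are parametrized by $u\in\mathbb F_p^r$ through $\mu(y_i)=\zeta_i\omega^{u_i}$. The action $(g\mu)(y)=\mu(g^{-1}yg)$ is linear on ratios of extensions, so it is affine in $u$.

Take the representatives $\eta$ from Proposition 4, and let $\tau_a$ be the numbered transversal of $\Gamma_\eta$. Then $(\eta,a)\mapsto\tau_a\eta$ is a bijection onto the set of extensions. Its inverse is tractable: canonize $\mu$ to get $t\mu=\eta$, and find the number of the coset $t^{-1}\Gamma_\eta$.

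We have $e_\lambda=\sum_\mu e_\mu$ and $ge_\mu g^{-1}=e_{g\mu}$. Thus $e_\mu ge_{\mu'}=0$ unless $g\mu'=\mu$. It follows that $\mathcal A_\nu$ is the orthogonal sum of the spaces $e_\mu\mathcal A_\nu e_{\mu'}$ with $\mu,\mu'$ in a common orbit, and that $e_\eta\mathcal A_\nu e_\eta=\mathcal A_{\nu_\eta}$. Define

$$
\Phi_\eta(x)_{ab}=\tau_a^{-1}\big(e_{\tau_a\eta}\,x\,e_{\tau_b\eta}\big)\tau_b. \tag{5}
$$

This maps each summand isometrically onto one matrix entry, so $\bigoplus_\eta\Phi_\eta$ is bijective and we may take $c_\eta=1$. It preserves adjoints. It is multiplicative because $\sum_be_{\tau_b\eta}$ is a central idempotent.

For the circuit, note that left multiplication by $\zeta_i^{-1}y_i$ acts on $e_\mu\mathcal A_\nu$ as the scalar $\omega^{u_i}$. Its powers are available by repeated squaring. Phase estimation over $\mathbb Z_p$ therefore writes $\mu$ into a register without garbage. Right multiplication likewise writes $\mu'$. Convert these registers in place to $(\eta,a)$ and $(\eta,b)$, and erase the duplicate $\eta$. Finally, multiply the group register by $\tau_a^{-1}$ on the left and by $\tau_b$ on the right. ∎

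### B. Reduction in the nondegenerate case

**Lemma 6.** *If the form is nondegenerate, write $|E:K|=p^{2r}$. Then $\nu$ has an efficient reduction, with $D=p^r$, to a single node $\nu'=(\Gamma',R',K',\lambda')$ satisfying*

$$
\Gamma'\le\Gamma\times\mathcal C,\qquad|\Gamma'|=8p\,|\Gamma|,\qquad|R':K'|=|R:E|.
$$

*Proof.* Lift a symplectic basis of $E/K$ to $y_1,z_1,\dots,y_r,z_r\in E$. After rescaling by roots of unity, the elements $y_ie_\lambda,z_ie_\lambda$ have order $p$ and commute as the $X_i,Z_i$ do. They generate an algebra of dimension $p^{2r}$, so this correspondence defines a $*$-isomorphism $\theta:e_\lambda\mathbb C[E]\to\mathrm{Mat}_{p^r}(\mathbb C)$. We abbreviate $\theta(ye_\lambda)$ to $\theta(y)$.

Conjugation by $g\in\Gamma$ induces a symplectic map $S$ on $E/K$. On each $X_i$ and $Z_i$ it agrees, through $\theta$, with conjugation by $W_S$ up to a $p$-th root of unity. A Pauli operator corrects these $2r$ phases. This gives a tractable element $C=C_g\in\mathcal C$ with

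$$
C\,\theta(y)\,C^\dagger=\theta(gyg^{-1})\quad\text{for all }y\in E. \tag{6}
$$

Let $\Gamma'$ be the group of all pairs $(g,C)\in\Gamma\times\mathcal C$ that satisfy (6). It is a central extension of $\Gamma$ by the $8p$ scalars of $\mathcal C$. Let $R'$ and $K'$ be the preimages of $R$ and $E$. Each of these three groups is generated by lifts $(g,C_g)$ of generators and one scalar.

For $(y,C)\in K'$, the operator $C^\dagger\theta(y)$ commutes with all matrices. We define $\lambda'$ by $\theta(y)=\lambda'(y,C)\,C$. This is a tractable character, and (6) shows that it is $\Gamma'$-invariant. Set

$$
\Phi(ge_\lambda)=C\otimes(g,C)e_{\lambda'}\qquad\text{for any }(g,C)\in\Gamma'. \tag{7}
$$

Since $\lambda'(1,\zeta I)=\zeta^{-1}$, the right side does not depend on the choice of $C$. It is therefore a unitary representation of $\Gamma$. On $y\in E$ it equals $\theta(y)\otimes e_{\lambda'}$, so on $K$ it is the scalar $\lambda$. Hence $\Phi$ is a well-defined $*$-homomorphism on $\mathcal A_\nu$.

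Let $\tau_j$ be the numbered transversal of $E$. Write $y^uz^w=\prod_iy_i^{u_i}\prod_iz_i^{w_i}$, so that $\theta(y^uz^w)=\phi_{uw}X^uZ^w$ for a tractable phase $\phi_{uw}$. Then

$$
\Phi(\tau_jy^uz^we_\lambda)=\phi_{uw}\,C_{\tau_j}X^uZ^w\otimes(\tau_j,C_{\tau_j})e_{\lambda'}. \tag{8}
$$

The arguments on the left form an orthogonal basis of $\mathcal A_\nu$ with equal norms. The right sides form such a basis of $\mathrm{Mat}_{p^r}(\mathcal A_{\nu'})$, because Pauli operators are orthogonal and different $j$ give different cosets of $K'$. Thus $\Phi$ is an isomorphism, and a positive multiple of it is an isometry.

Equation (8) also gives the circuit. Invert (3) for the transversal $\tau_jy^uz^w$ to obtain $|j,u,w\rangle$. With cyclic Fourier transforms and additions, perform

$$
|u,w\rangle\longmapsto\phi_{uw}\,p^{-r/2}\sum_{b\in\mathbb F_p^r}\omega^{w\cdot b}|b+u\rangle|b\rangle.
$$

Apply $C_{\tau_j}$ to the first of these two registers, controlled on $j$. Finally, apply (3) at $\nu'$ with the transversal $(\tau_j,C_{\tau_j})$. ∎

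*Remark.* One could describe $\mathcal A_{\nu'}$ by a new cocycle on $\Gamma/E$. Evaluating it recursively would call the previous cocycle several times, at a cost exponential in the depth. With Lemma 6, every group in the recursion lies in a direct product $G\times\mathcal C_1\times\mathcal C_2\times\cdots$, where multiplication is componentwise.

### C. Assembling the transform

**Lemma 7 (Last step).** *If $K=R$, then $\nu$ has an efficient reduction in which every $\mathcal A_{\nu_\eta}$ is $\mathbb C$. The matrices $\Phi_\eta(ge_\lambda)$ can be computed to error $\delta$ in time $\mathrm{poly}(n,k,\log\frac1\delta)$.*

In this case $\dim\mathcal A_\nu\le k$, so the algebra can be decomposed explicitly. Appendix A.4 gives the details.

**Theorem 8 (QFT over any finite group).** *Given a black-box group $G$, a quantum preprocessing step of time $\mathrm{poly}(n,k)$ fixes, with probability $1-2^{-\Omega(n)}$, a complete set of unitary irreps with labels of length $\mathrm{poly}(n)$. For every $\epsilon>0$, the corresponding $F_G$ is implemented to operator norm error $\epsilon$ by an efficiently constructible circuit of size $\mathrm{poly}(n,k,\log\frac1\epsilon)$. Within the same bound one can compute $d_\rho$, and any entry $\rho(g)_{ab}$ to error $\epsilon$.*

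*Proof.* Starting at the root, apply Lemma 5 or 6 until $K=R$, and then apply Lemma 7.

We first check that all nodes are small. No step increases $|\Gamma:R|$, and each divides $|R:K|$ by at least $|E:K|$. Along any path, the product of the numbers $|E:K|$ is therefore at most $2^n$, and there are at most $n+1$ steps. A use of Lemma 6 multiplies $|\Gamma|$ by $8p\le|E:K|^2$ and adds $O(r^2\log p)$ bits to the encoding. So every node has $|\Gamma|\le2^{3n}$, elements of $O(n^2)$ bits, and character values of order at most $2^{3n}$. Its group law is tractable by Lemma 2 and the preceding remark. One polynomial thus bounds the cost of all steps.

The circuit runs level by level, idling on paths that have ended. At each level it computes the current node from the labels $\eta$ written so far, applies (4), and uncomputes the node. The sequence of labels is the name of an irrep $\rho$, and $d_\rho$ is the product of the $D_\eta$ along its path. At the end, we merge the row indices into one mixed-radix integer, and likewise the column indices.

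The composed algebra map is a $*$-isomorphism $\mathbb C[G]\to\bigoplus_\rho\mathrm{Mat}_{d_\rho}(\mathbb C)$. Its components are therefore a complete set of inequivalent unitary irreps. The composed isometry is

$$
|x\rangle\longmapsto\sum_\rho c_\rho\sum_{a,b}\hat x(\rho)_{ab}|\rho,a,b\rangle,\qquad c_\rho>0.
$$

The central idempotent of $\rho$ has squared norm $d_\rho^2/|G|$, and its image has squared norm $c_\rho^2d_\rho$. Hence $c_\rho=\sqrt{d_\rho/|G|}$, and the isometry is exactly (2). Errors add, so accuracy $O(\epsilon/n)$ per level suffices.

To compute $\rho(g)_{ab}$, follow the path $\rho$ with the digits of $a$ and $b$. By (5), a commuting step gives zero unless $\tau_a^{-1}g\tau_b\in\Gamma_\eta$, in which case this element replaces $g$. By (7), a nondegenerate step contributes an entry of $C_g$ and replaces $g$ by $(g,C_g)$. An entry of a Clifford circuit is a normalized quadratic exponential sum modulo $p$ (modulo $4$ if $p=2$), and such sums can be evaluated in polynomial time [24]. Lemma 7 supplies the last factor. ∎

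## VI. Performing group operations on quantum states

As in [1], the filter is given by an oracle

$$
O_{\mathcal Fm}:|\rho,a,b\rangle|0\rangle\mapsto|\rho,a,b\rangle|\hat m(\rho)_{ab}\rangle,\qquad|\hat m(\rho)_{ab}|\le1,
$$

which refers to the irreps used by the QFT. Theorem 8 lets us build this oracle for any filter listed on polynomially many group elements. Let $s$ bound the number of nonzero entries in each row and column of each $\hat m(\rho)$, with their positions given by oracles. If $s$ is an upper bound on $d_{\max}$, no position oracles are needed, since $d_\rho$ is tractable.

**Lemma 9 (Block encoding over any finite group).** *For each group operation $M$, the matrix $M/s$ can be block encoded to error $\epsilon$ with $O(1)$ filter queries and $\mathrm{poly}(n,k,\log\frac1\epsilon)$ gates.*

*Proof.* For the two convolutions, $M=F_G^\dagger BF_G$, where $B$ is $s$-sparse and its entries are given by the oracle. The corresponding cross-correlation is $M^T=\overline{F_G}^{\,\dagger}B^T\overline{F_G}$, and a circuit for $\overline{F_G}$ is obtained by conjugating each gate. Combine Theorem 8 with Section III C. ∎

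From now on, let $\beta\ge1$ be a known upper bound on $\|M^{-1}\|=\kappa/\|M\|$. Input states are given by preparation circuits and their inverses.

**Theorem 10 (Applying group operations).** *For every finite group and each group operation $M$, one can prepare a state $\epsilon$-close to $M|x\rangle/\|M|x\rangle\|$, with constant flagged success probability, using $O(s\beta)$ filter queries and preparations of $|x\rangle$, and*

$$
s\beta\cdot\mathrm{poly}\big(n,k,\log\tfrac\beta\epsilon\big)
$$

*further gates. In particular, $\beta\cdot\mathrm{poly}(n,d_{\max},\log\frac\beta\epsilon)$ gates suffice for every finite group, and $s\beta\cdot\mathrm{poly}(n,\log\frac\beta\epsilon)$ suffice for every solvable group.*

*Proof.* Use Lemma 9 with error $O(\epsilon/(s\beta))$. The success amplitude is $\Omega(1/(s\beta))$, and amplitude amplification [25] gives the bound. The special cases follow from (F1) with $s=d_{\max}$, and from $k=1$. ∎

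Both remaining group parameters reflect real obstacles.

**Proposition 11 (Limits).**

*(a) For every $G$ with $d_{\max}\ge3$, convolution to small constant error, given only $O_{\mathcal Fm}$, needs $\Omega(\sqrt{d_{\max}})$ queries. This holds even when $M$ is unitary.*

*(b) Suppose that Lemma 9 holds for $s=1$ with efficiently constructible circuits of size $\mathrm{poly}(n,\log\frac1\epsilon)$, for all finite groups and some polynomial-length labeling of their irreps. Then graph isomorphism is in BQP.*

*Proof.* (a) We use the search reduction for black-box unitaries [26]. Fix $\rho$ of dimension $d_{\max}$. Let $\hat m(\rho)$ be the permutation matrix that exchanges $1$ with an unknown $j\geq2$, and let all other blocks be identities. A filter query can be simulated with $O(1)$ queries to an oracle marking $j$. Convolution sends $F_G^\dagger|\rho,1,1\rangle$ to $F_G^\dagger|\rho,j,1\rangle$, which reveals $j$. The search lower bound [21] applies.

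(b) Let $G=A\rtimes S_v$ with $A=\mathbb Z_2^{\binom v2}$. A graph $Y$ on $v$ vertices defines the character $\chi_Y(a)=(-1)^{Y\cdot a}$ of $A$. The state $\psi_Y\propto e_{\chi_Y}\sum_{\pi\in S_v}\pi$ is a uniform superposition with known signs, so it is easy to prepare. It satisfies $a\psi_Y=\chi_Y(a)\psi_Y$ and $\pi\psi_Y=\psi_{\pi Y}$.

The states $\psi_{\pi Y}$ span an irreducible module $\rho_Y$, because $A$ acts on them by distinct characters that $S_v$ permutes transitively. Restricting to $A$ shows that $\rho_Y\cong\rho_{Y'}$ exactly when $Y\cong Y'$. Now take $\hat m(\rho)=\pm I$ according to the $j$-th bit of the label of $\rho$. A Hadamard test on $\psi_Y$ reads the $j$-th bit of $\rho_Y$. Comparing the labels of two graphs decides whether they are isomorphic. ∎

*Remark.* Consider any family of groups with efficient group laws and $n=\mathrm{polylog}|G|$. Theorem 10 and part (a) settle when the Fourier-oracle problem of [1] is efficient. All filters with polylogarithmic $\beta$ can be applied in polylogarithmic time **if and only if** $d_{\max}=\mathrm{polylog}|G|$.

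## VII. Inverting group operations

**Proposition 12 (Deconvolution).** *For every finite group, a state $\epsilon$-close to $M^{-1}|y\rangle/\|M^{-1}|y\rangle\|$ can be prepared, with constant flagged success probability, using $O(s\beta\log\frac1\epsilon)$ filter queries and preparations of $|y\rangle$, and $s\beta\cdot\mathrm{poly}(n,k,\log\frac\beta\epsilon)$ further gates.*

*Proof.* Given a block encoding of a matrix whose inverse has norm at most $s\beta$, the solver of [16, Theorem 11] makes $O(s\beta\log\frac1\epsilon)$ calls. Apply it to Lemma 9, dividing the allowed error among the calls. ∎

*Remark.* If $\|M\|\le1$, running the solver of [17] on the sparse matrix $B$ lowers the number of filter queries to $O(\sqrt s\,\beta\log\frac1\epsilon)$.

The next result has no Fourier basis in its statement. For an explicitly listed filter, [1] block encodes the inverse with a polynomial of degree $O(\beta\log\frac\beta\epsilon)$. When $d_{\max}$ is small, the cost can be made polylogarithmic in $\beta$.

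**Proposition 13 (Fast inversion of explicit filters).** *Let $m$ be given as a list of $w$ nonzero values with $\|m\|_1\le1$, and let $d\ge d_{\max}$ be known. For every finite group, $M^{-1}/(2\beta)$ can be block encoded to error $\epsilon$ with $\mathrm{poly}(n,d,w,\log\frac\beta\epsilon)$ gates.*

*Proof.* We treat convolution, and the other operations follow as in Lemma 9. Apply $F_G$. Controlled on $\rho$, compute $\hat m(\rho)$ to $O(\log\frac{d\beta}\epsilon)$ bits by Theorem 8. Compute a circuit for a unitary dilation of $\hat m(\rho)^{-1}/(2\beta)$, which has dimension at most $2d$. Run this circuit on the row register and one ancilla, and uncompute its description. Then apply $F_G^\dagger$. The bound follows from (F1). ∎

Preparing the normalized solution still takes $O(\beta/\|M^{-1}|y\rangle\|)$ rounds of amplitude amplification.

## VIII. Example application for unitriangular groups

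Let $G$ be the group of $v\times v$ upper unitriangular matrices over $\mathbb F_q$. It is nilpotent, so Theorem 8 gives a QFT with $\mathrm{poly}(v,\log q,\log\frac1\epsilon)$ gates. This is compatible with wildness, because the circuit never lists or counts the irreps. Each branch of the superposition computes one path of the recursion.

Consider filters $\hat m(\rho)=\sigma_\rho I$, where the signs $\sigma_\rho$ come from a four-wise independent hash of the label. Each such $M$ is unitary, and Theorem 10 applies it in polynomial time with $s=\beta=1$.

For comparison with the sum-of-unitaries method, write $m(g)=S_g/|G|$, where $S_g=\sum_\rho\sigma_\rho d_\rho\overline{\chi_\rho(g)}$ and $\chi_\rho$ is the character of $\rho$. The $q^{v-1}$ one-dimensional characters alone give $\mathbb E|S_g|^2\ge q^{v-1}$. Four-wise independence gives $\mathbb E|S_g|^4\le3(\mathbb E|S_g|^2)^2$. By Hölder's inequality,

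$$
\mathbb E\|m\|_1=\frac1{|G|}\sum_g\mathbb E|S_g|\ge\sqrt{q^{v-1}/3}.
$$

On these filters the first algorithm of [1] therefore has exponential average cost. The second needs a QFT which, to our knowledge, was not previously available.

## IX. Discussion

Convolution, cross-correlation and deconvolution in the Fourier regime can be carried out from the group law alone, with an overhead polynomial in the index of the solvable radical. The transform of Theorem 8 can also be used in other algorithms that assume a non-abelian QFT, although it does not by itself solve the hidden subgroup problem.

Our polynomials have large degree, and specialized circuits remain preferable where they exist. The construction also chooses its own labels and bases. Matrix entries in these bases are efficiently computable, but we give no conversion from an arbitrary externally specified basis. A natural next question is whether the bound extends to all groups whose non-abelian composition factors have bounded order. Proposition 11(b) does not obstruct this.

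## Appendix A: Deferred proofs

### 1. Subgroup computations (Lemma 1)

Orders decide membership in subgroups of $R$. They also decide membership in $R$ itself, since $\langle R,g\rangle$ is solvable for each $g\in\Gamma$. We can therefore compute normal closures and the derived series of $R$ by adding conjugates and commutators until nothing new appears.

Insert generators one at a time into the abelian factors, and factor the resulting indices. This gives a subnormal chain $R=R_1>\dots>R_{l+1}=1$ with prime indices $p_i$ and $R_i=\langle b_i,R_{i+1}\rangle$. Each element of $R$ is uniquely $b_1^{a_1}\cdots b_l^{a_l}$ with $0\le a_i<p_i$. The exponents are found by $l$ discrete logarithms modulo subgroups. The $b_i$ come with straight-line programs in the original generators.

*(a), (b).* First let $H\le R$. The standard echelon procedure [27, Section 8.3] uses polynomially many group operations and exponent computations. It returns the set $J$ of positions $j$ with $H\cap R_j\not\le R_{j+1}$. It also returns the unique generators $h_j\in H\cap R_j$ that have exponent $1$ at $j$ and $0$ at the other positions of $J$.

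Right multiplication by powers of the $h_j$, in increasing order, clears the exponents of any element of $R$ on $J$. The elements whose exponents vanish on $J$ thus meet every left coset of $H$. There are $|R:H|$ of them, so they form a transversal, numbered by the remaining exponents.

For general $H$, enumerate the at most $k$ cosets of $R$. Schreier's lemma gives generators of $H\cap R$. Its echelon generators, together with the reduced representatives of its cosets in $H$, depend only on $H$. A transversal of $H$ consists of the products $c\tau$, where $c$ represents a left coset of $RH$ and $\tau$ lies in the transversal of $H\cap R$ in $R$. To decompose $g$, try all $c$ and all coset representatives $h$ of $H\cap R$ in $H$ until $c^{-1}gh^{-1}\in R$. Then decompose that element.

*(c).* Build chains for $H$ and for its image $\varphi(H)$. Straight-line programs then give values and lifts. The kernel is the normal closure of the lifted power and conjugate relators of $\varphi(H)$, together with the elements $h\tilde h^{-1}$. Here $h$ is a generator of $H$ and $\tilde h$ is the computed lift of $\varphi(h)$.

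*(d).* Take the last nontrivial term of the derived series of $D/K$. Let $e$ be its exponent and $p$ the least prime dividing $e$. Its $(e/p)$-th powers form a nontrivial elementary abelian normal subgroup of $\Gamma/K$. Orders and discrete logarithms give a basis, coordinates and the matrices of conjugation. Repeated use of Rónyai's algorithm finds a minimal invariant subspace. ∎

### 2. Finding the solvable radical

An element lies in the radical exactly when its normal closure is solvable. Nearly uniform sampling, normal closure and solvability testing have polynomial-time Monte Carlo algorithms in black-box groups [28].

For $k'=1,2,4,\dots$, draw $O(k'n)$ elements, and let $R$ be generated by those normal closures that are solvable. Stop if coset enumeration shows that $|G:R|\le k'$. A proper subgroup of the radical has index at least $2k$, so it is never accepted while $k'<2k$. As long as $R$ is proper, each sample enlarges it with probability $\Omega(1/k)$, and at most $n$ enlargements are possible. The first $k'\ge k$ thus succeeds with probability $1-2^{-\Omega(n)}$.

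### 3. Clifford operators (Lemma 2)

We use the Fourier gate, the gates $|a,b\rangle\mapsto|a,b+ca\rangle$, and the phase gates $|a\rangle\mapsto\omega^{ca^2}|a\rangle$. When $p=2$, the phase gate is $\mathrm{diag}(1,i)$ instead. Symplectic Gaussian elimination produces a circuit $W_S$ of $O(r^2)$ such gates [29].

Pauli operators can be conjugated through these circuits classically, including their phases. It therefore suffices to identify $W=W_SW_{S'}W_{SS'}^\dagger$. Its symplectic action is trivial, so $W=\xi X^uZ^w$, where $u$ and $w$ are read from its action on the Pauli generators. We claim that $\xi^8=1$.

For $p=2$, every gate has finite order, so taking determinants shows that $\xi$ is a root of unity. All entries lie in $\mathbb Q(e^{i\pi/4})$, which forces $\xi^8=1$.

For odd $p$ we use a standard determinant argument for the Weil representation. Every gate commutes with the parity operator $|a\rangle\mapsto|-a\rangle$ on $\mathbb F_p^r$, so $u=w=0$. Let $\Delta$ be the determinant on the even subspace divided by the determinant on the odd subspace. The dimensions differ by one, so $\Delta(\xi I)=\xi$. A Fourier gate has order four, an addition gate is real orthogonal, and a phase gate has $\Delta=1$. Thus $\Delta^4=1$ on all gates, and $\xi^4=1$.

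So $\mathcal C$ is a finite set of unitaries closed under multiplication, and hence a group. Phase estimation to constant precision identifies $\xi$, which makes products tractable. The case $S'=S^{-1}$ gives inverses. The action of an element by conjugation determines $(u,w,S)$, so the encoding is unique. ∎

### 4. The last step (Lemma 7)

Let $q=|\Gamma:K|\le k$, and index a transversal by $\Gamma/K$. The elements $f_i=\tau_ie_\lambda$ satisfy $f_if_j=\alpha(i,j)f_{ij}$ for tractable roots of unity $\alpha(i,j)$. Let $b_i$ be a $q$-th root of $\prod_l\alpha(i,l)$. Multiplying the identities

$$
\alpha(i,j)\,\alpha(ij,l)=\alpha(j,l)\,\alpha(i,jl)
$$

over all $l$ gives $\big(\alpha(i,j)b_{ij}/(b_ib_j)\big)^q=1$. Hence $\{\zeta f_i/b_i:\zeta^q=1\}$ is a group of order $q^2$ with a known multiplication table. The irreps of $\mathcal A_\nu$ are those irreps of this group in which $\zeta e_\lambda$ acts as the scalar $\zeta$.

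Babai and Rónyai [30] compute exact matrices for all complex irreps $\sigma$ of a group from its multiplication table, in deterministic polynomial time. To make $\sigma$ unitary, take the Cholesky factorization $T^\dagger T=\sum_g\sigma(g)^\dagger\sigma(g)$ and replace $\sigma$ by $T\sigma T^{-1}$. The sum lies between $I$ and $2^{\mathrm{poly}(q)}I$. So these fixed unitary matrices can be evaluated to error $\delta$ in time $\mathrm{poly}(q,\log\frac1\delta)$.

For the circuit, invert (3) and apply

$$
|i\rangle\longmapsto\sum_\sigma\sqrt{d_\sigma/q}\,\sum_{a,b}\sigma(f_i)_{ab}\,|\sigma,a,b\rangle.
$$

This $q\times q$ matrix is unitary, being the restriction of $F_\Gamma$ to $\mathcal A_\nu$. Compute its decomposition into $O(q^2)$ two-level unitaries reversibly from $\nu$, execute them, and uncompute the decomposition. ∎

## References

[1] G. Castelazo, Q. T. Nguyen, G. De Palma, D. Englund, S. Lloyd and B. T. Kiani, Quantum algorithms for group convolution, cross-correlation, and equivariant transformations, Phys. Rev. A 106, 032402 (2022).

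[2] C. Bruinsma, P. M. Posta, J. Stokvis, D. Grinko and M. Ozols, Quantum Fourier transform toolbox, arXiv:2608.28573.

[3] D. Poquillon, Perspectives on the hidden subgroup problem over unitriangular groups, arXiv:2611.23590.

[4] P. Høyer, Efficient quantum transforms, arXiv:quant-ph/9702028.

[5] R. Beals, Quantum computation of Fourier transforms over symmetric groups, STOC (1997).

[6] C. Moore, D. Rockmore and A. Russell, Generic quantum Fourier transforms, ACM Trans. Algorithms 2, 707 (2006).

[7] M. Püschel, M. Rötteler and T. Beth, Fast quantum Fourier transforms for a class of non-abelian groups, arXiv:quant-ph/9807064.

[8] I. M. Isaacs, *Character Theory of Finite Groups* (Academic Press, 1976).

[9] Q. Cheng, Quasi-linear Fourier transforms for solvable groups and for $SL_2(\mathbb F_q)$, arXiv:2612.42441.

[10] J. Watrous, Quantum algorithms for solvable groups, STOC (2001).

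[11] G. Ivanyos, F. Magniez and M. Santha, Efficient quantum algorithms for some instances of the non-abelian hidden subgroup problem, Int. J. Found. Comput. Sci. 14, 723 (2003).

[12] E. M. Luks, Computing in solvable matrix groups, FOCS (1992).

[13] L. Babai and E. M. Luks, Canonical labeling of graphs, STOC (1983).

[14] D. A. Suprunenko, *Matrix Groups* (AMS, 1976).

[15] A. Gilyén, Y. Su, G. H. Low and N. Wiebe, Quantum singular value transformation and beyond, STOC (2019), arXiv:1806.01838.

[16] P. C. S. Costa et al., Optimal scaling quantum linear-systems solver via discrete adiabatic theorem, PRX Quantum 3, 040303 (2022).

[17] C. Bravo-Prieto, A. W. Harrow and R. Kothari, An optimal quantum linear systems algorithm, arXiv:2609.35660.

[18] Y. Tong, D. An, N. Wiebe and L. Lin, Phys. Rev. A 104, 032422 (2021).

[19] J. P. Cossey, Z. Halasi, A. Maróti and H. N. Nguyen, On a conjecture of Gluck, arXiv:1402.0366.

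[20] P. P. Pálfy, J. Algebra 77, 127 (1982); T. R. Wolf, Canad. J. Math. 34, 1097 (1982).

[21] C. H. Bennett, E. Bernstein, G. Brassard and U. Vazirani, SIAM J. Comput. 26, 1510 (1997).

[22] P. W. Shor, SIAM J. Comput. 26, 1484 (1997).

[23] L. Rónyai, Computing the structure of finite algebras, J. Symbolic Comput. 9, 355 (1990).

[24] J.-Y. Cai, X. Chen, R. Lipton and P. Lu, On tractable exponential sums, FAW (2010).

[25] G. Brassard, P. Høyer, M. Mosca and A. Tapp, Contemp. Math. 305, 53 (2002).

[26] D. W. Berry and A. M. Childs, Quantum Inf. Comput. 12, 29 (2012).

[27] D. F. Holt, B. Eick and E. A. O'Brien, *Handbook of Computational Group Theory* (Chapman & Hall/CRC, 2005).

[28] L. Babai, Local expansion of vertex-transitive graphs and random generation in finite groups, STOC (1991); L. Babai, G. Cooperman, L. Finkelstein, E. Luks and Á. Seress, J. Comput. Syst. Sci. 50, 296 (1995).

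[29] E. Hostens, J. Dehaene and B. De Moor, Phys. Rev. A 71, 042315 (2005).

[30] L. Babai and L. Rónyai, Computing irreducible representations of finite groups, Math. Comp. 55, 705 (1990).
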